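\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Ga}{\Gamma}
\newcommand{\XA}{X_{\mathbb{A}}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\nug}{\nu_{\operatorname{Gauss}}}
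\newcommand{\tmu}{\widetilde{\mu}}
\newcommand{\smat}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}

\begin{document}

\title[Continued fractions of multiples]{On the continued fractions of the multiples of a fixed irrational}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if $\alpha$ is badly approximable, then every finite pattern occurs infinitely often in the continued fraction expansion of some integer multiple $n\alpha$. Moreover, $n$ can be chosen so that infinitely many initial segments of the expansion have nearly the Gauss--Kuzmin statistics. This settles a question of Einsiedler, Fishman and Shapira, whose answer was known for quadratic irrationals and under a positive entropy assumption. The main theorem of the paper says that every orbit of the adelic diagonal group on $\PGL_2(\bQ)\backslash\PGL_2(\bA)$ is closed or dense. We also classify the invariant Radon measures of this action, finite or not. The tools are the mixing argument of Aka and Shapira, Lindenstrauss's classification of the invariant probability measures, and a sieve estimate which controls the cusp.
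\end{abstract}
\maketitle

\section{Introduction}

\subsection{Continued fractions}
We write $a_1(\beta),a_2(\beta),\dots$ for the digits of the continued fraction expansion (c.f.e) of an irrational number $\beta$, ignoring its integer part. A \emph{pattern} is a finite sequence $w=(w_1,\dots,w_k)$ of positive integers. Its frequency in the first $N$ places of the c.f.e is
\[
D_N(\beta,w)=\frac1N\#\{0\le i<N:(a_{i+1}(\beta),\dots,a_{i+k}(\beta))=w\}.
\]
Let $I_w\subset[0,1]$ be the interval of numbers whose c.f.e begins with $w$, and let $\nug$ be the measure $\frac{dx}{(1+x)\log 2}$ on $[0,1]$. By the ergodic theorem, $D_N(\beta,w)\to\nug(I_w)>0$ for almost every $\beta$. At the other extreme are the \emph{badly approximable} numbers, whose digits are bounded and which therefore miss most patterns.

\subsection{Multiples of a badly approximable number}
If $\alpha$ is badly approximable, then so is each multiple $n\alpha$. Einsiedler, Fishman and Shapira asked whether the multiples, taken together, nevertheless display every pattern \cite[Question 5.7]{EFS}: given $\alpha$ and $w$, is there an $n\in\bN$ such that $w$ occurs infinitely often in the c.f.e of $n\alpha$?

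The answer is positive for quadratic irrationals by the work of Aka and Shapira \cite{AS}, and for digit sequences of positive entropy by recent work of Aka and Gonen Cohen \cite{AG}. The following theorem, which is the simplest of our results to state, answers the question in full.

\begin{theorem}\label{t:intro}
Let $\alpha$ be an irrational number whose digits are bounded by $M$.
\begin{enumerate}
\item For every pattern $w$ there is $n\in\bN$ such that $w$ occurs infinitely often in the c.f.e of $n\alpha$. One can bound $n$ in terms of $w$ and $M$ alone.
\item For every finite set $\mathcal W$ of patterns and every $\epsilon>0$ there is $n\in\bN$ such that, for infinitely many $N$,
\[
|D_N(n\alpha,w)-\nug(I_w)|<\epsilon\qquad\text{for all }w\in\mathcal W.
\]
\end{enumerate}
\end{theorem}

Behind it stand rigidity statements for the adelic diagonal group which involve no assumption on entropy or on escape of mass.

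\subsection{Structure of the paper}
In \S\ref{s:results} we extend part (1) beyond the badly approximable numbers and discuss earlier work and open problems. Notation is fixed in \S\ref{s:prelim}. In \S\ref{s:main} we state the main Theorem~\ref{t:main}, on orbit closures, together with Theorem~\ref{t:radon}, on Radon measures, and Theorem~\ref{t:equi}, on equidistribution. In \S\ref{s:relations} we say where the ideas come from. The main theorem is proved in \S\ref{s:pmain} using Theorem~\ref{t:radon}, whose proof is postponed to \S\ref{s:pradon}. Theorem~\ref{t:equi} is proved in \S\ref{s:pequi}. In \S\ref{s:cf} we return to continued fractions.

\section{Some results and open problems}\label{s:results}

\subsection{Results}
\begin{definition}
An irrational $\alpha$ has a \emph{recurrent ray} if there is an infinite sequence $b_1,b_2,\dots$ such that each pattern $(b_1,\dots,b_k)$ occurs infinitely often in the c.f.e of $\alpha$.
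\end{definition}
By the pigeonhole principle, this holds as soon as the c.f.e contains arbitrarily long runs of digits bounded by a fixed number.

\begin{theorem}\label{t:ray}
If $\alpha$ has a recurrent ray, then every pattern occurs infinitely often in the c.f.e of $n\alpha$ for some $n\in\bN$.
\end{theorem}

Some assumption on $\alpha$ is needed.

\begin{example}
We construct $\alpha$, with digits $a_i$ and convergents $p_i/q_i$, inductively. Choose $a_{2i-1}\ge i$ so that $q_{2i-1}$ is a prime larger than $i$, and then $a_{2i}\ge i$ so that $i!$ divides $q_{2i}$. Fix $n$. For large $i$ it divides $q_{2i}$ and $a_{2i}$. Any two consecutive ones among the vectors $V_{2i}=(q_{2i}/n,p_{2i})$, $V_{2i+1}=(q_{2i+1},np_{2i+1})$ then form a basis of $\bZ^2$, their slopes tend to $n\alpha$, and
\[
V_{2i}=\tfrac{a_{2i}}{n}V_{2i-1}+V_{2i-2},\qquad V_{2i+1}=na_{2i+1}V_{2i}+V_{2i-1}.
\]
So the digits of $n\alpha$ are eventually $\dots,a_{2i}/n,na_{2i+1},\dots$. They tend to infinity, and no pattern occurs infinitely often in any multiple of $\alpha$.
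\end{example}

\subsection{References to existing results}
Answering a question of Boshernitzan, it was shown in \cite[Theorem 1.11]{EFS} that $\sup_n\limsup_i a_i(n\alpha)=\infty$ for every irrational $\alpha$. That argument averages over $n$ and applies Theorem~\ref{t:lind} below. It does not produce a prescribed pattern, because the averages might lose all their mass in the cusp.

For quadratic $\alpha$, Aka and Shapira \cite{AS} proved that the statistics of $k^j\alpha$ tend to those of $\nug$, with a rate. Aka and Gonen Cohen \cite{AG} ruled out loss of mass for the Hecke neighbours of an ergodic measure of positive entropy. They deduced a positive answer to the question above when the limit set of the geodesic of $\alpha$ carries such a measure, and so for all badly approximable $\alpha$ outside a set of Hausdorff dimension zero. Aperiodic digit sequences of zero entropy, such as automatic or Sturmian ones, are covered by neither paper. On the other hand, both papers can take $n$ to be a power of a given prime, which we cannot, and unlike those of \cite{AS} our results are not effective.

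Theorem~\ref{t:main} is an adelic counterpart of Margulis's conjectures on orbits of diagonal groups \cite{Mar}. When only finitely many places act, orbit closures need not be homogeneous \cite{Mau,To}. For the adelic group the invariant probability measures were classified by Lindenstrauss \cite{Li1}, building on \cite{BL,Li2}. As far as we recall, the question whether the infinite ergodic Radon measures are also homogeneous is raised in his survey \cite{Li3}. Theorem~\ref{t:radon} shows that they are.

\subsection{Some open problems}
\begin{enumerate}
\item Give an explicit bound for $n$ in Theorem~\ref{t:intro}(1).
\item Does the convergence in Theorem~\ref{t:equi} hold along a set of integers of density one?
\item Extend Theorems~\ref{t:main} and~\ref{t:radon} to $\PGL_d$.
\end{enumerate}

\section{Preliminaries}\label{s:prelim}

\subsection{The adelic extension}
Let $\bA$ be the ring of adeles of $\bQ$. The letters $v,v'$ denote places and $p,q$ denote primes. Put
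\[
G=\PGL_2(\bA),\quad G_v=\PGL_2(\bQ_v),\quad \Ga=\PGL_2(\bQ),\quad K_f=\PGL_2(\widehat{\bZ}).
\]
Let $\XA=\Ga\backslash G$ and $X=\PGL_2(\bZ)\backslash G_\infty$, with invariant probability measures $m$ and $m_X$. We identify $X$ with $\XA/K_f$. The projection $\pi:\XA\to X$ is proper and commutes with the action of $G_\infty$. Groups act on these spaces from the right, and $\mu g$ is the translate of a measure $\mu$ by $g$.

For an idele $r$ let $d(r)=\smat{1&0\\0&r}$. For $r\in\bQ_v^\times$ we write $d_v(r)$ for the element which equals $\smat{1&0\\0&r}$ at $v$ and is trivial elsewhere. For $n\in\bN$ we write $d_f(n)$ for the finite part of $d(n)\in\Ga$. Set
\[
T=d(\bA^\times),\quad T_\infty=d_\infty(\bR^\times),\quad T_0=T\cap K_f,\quad A=\{d_\infty(e^t):t\in\bR\}.
\]
The action of $A$ on $X$ is the geodesic flow. We also use the semigroup
\[
T^+=\{d(r):|r_p|_p\le1\text{ for all }p\}=T_\infty T_0\{d_f(n):n\in\bN\}.
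\]
Let $u(\beta)=\smat{1&\beta\\0&1}$. For $\beta\in\bR$ let $u_\infty(\beta)$ be this matrix placed in $G_\infty$, and let $x_\beta=\Ga u_\infty(\beta)$. Since $d(n)^{-1}u(\beta)d(n)=u(n\beta)$, we have
\begin{equation}\label{e:multiples}
x_{n\beta}=x_\beta\, d_f(n)\,d_\infty(n).
\end{equation}
Thus the geodesics of all the multiples of $\beta$ are projections of translates of one orbit in $\XA$.

The group $G_v$ acts on $\bP^1(\bQ_v)=\bQ_v\cup\{\infty\}$ by M\"obius maps. The \emph{endpoints} of $g\in G$ at $v$ are $g_v0$ and $g_v\infty$. They depend only on $gT$. Whether a real endpoint is rational, that is, belongs to $\bP^1(\bQ)$, depends only on $\Ga g$.

\subsection{Two known results}
The determinant maps $\XA$ onto the compact group $\Delta=\bA^\times/\bQ^\times(\bA^\times)^2$, on which $T_0$ acts transitively. The fibres are the orbits of $\SL_2(\bA)$, and the fibre over the identity is the quotient of $\SL_2(\bQ)\backslash\SL_2(\bA)$ by the compact centre of $\SL_2(\bA)$.

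\begin{theorem}[Lindenstrauss \cite{Li1}; see also {\cite[\S5]{EFS}}]\label{t:lind}
The only $T$-invariant probability measure on $\XA$ is $m$.
\end{theorem}
In \cite{Li1} the statement is that the Haar measure is the only probability measure on $\SL_2(\bQ)\backslash\SL_2(\bA)$ invariant under the diagonal subgroup of $\SL_2(\bA)$. The version above follows by applying this to the conditional measure on the fibre over the identity of $\Delta$.

\begin{lemma}\label{l:mixing}
Let $E,E'\subset\XA$ be measurable with $ET_0=E$, and let $v$ be a place. Then $m(Ed_v(r)\cap E')\to m(E)m(E')$ as $|r|_v$ tends to $0$ or to $\infty$.
\end{lemma}
\begin{proof}
By strong approximation, the $\SL_2(\bQ_v)$-invariant vectors of $L^2(\XA)$ are the functions on $\Delta$. The projection of $1_E$ to this space is $T_0$-invariant, hence constant. On the orthogonal complement the matrix coefficients of $G_v$ vanish at infinity by the Howe--Moore theorem \cite{HM}.
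\end{proof}

\subsection{Cusps and heights}
A \emph{cusp} is a point $\zeta\in\bP^1(\bQ)$. Represent it by a column vector $\mathbf u\in\bQ^2$, and for $g\in G$ define
\[
z_v(\zeta,g)=g_v^{-1}\zeta\in\bP^1(\bQ_v),\qquad
H(\zeta,g)=\prod_v\frac{|\det g_v^{-1}|_v}{\|g_v^{-1}\mathbf u\|_v^2}.
\]
Here $\|\cdot\|_v$ is the maximum norm at every place, the real one included. By the product formula these quantities do not depend on the representatives, and do not change when $(\zeta,g)$ is replaced by $(\gamma\zeta,\gamma g)$ with $\gamma\in\Ga$. We omit the index of an absolute value when the place is clear.

\begin{lemma}\label{l:height}
Put $\rho(z)=\min(|z|,|z|^{-1})$.
\begin{enumerate}
\item Replacing $g$ by $gd_v(r)$ multiplies $z=z_v(\zeta,g)$ by $r$ and does not change $z_{v'}$ for $v'\ne v$. It multiplies $H(\zeta,g)$ by $|r|$ if $z=0$, by $|r|^{-1}$ if $z=\infty$, and by $\rho(rz)/\rho(z)$ otherwise. In particular, this factor always lies between $|r|$ and $|r|^{-1}$.
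\item Let $\zeta\neq\zeta'$, and let $S$ be a finite set of primes at each of which $|z_p(\zeta,g)|$ and $|z_p(\zeta',g)|$ are both smaller than $1$ or both larger than $1$. Then
\[
H(\zeta,g)H(\zeta',g)\le4\prod_{p\in S}p^{-2}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
If $g_v^{-1}\mathbf u=(x,y)$, then $z=x/y$, and the translation replaces $(x,y)$ by $(x,y/r)$. This gives (1). By the product formula,
\[
H(\zeta,g)H(\zeta',g)=\prod_v\left(\frac{|\det(g_v^{-1}\mathbf u,g_v^{-1}\mathbf u')|}{\|g_v^{-1}\mathbf u\|\,\|g_v^{-1}\mathbf u'\|}\right)^2.
\]
The quotient is at most $2$ at the real place, at most $1$ at every prime, and at most $1/p$ at $p\in S$.
\end{proof}

Let $\hgt(\Ga g)=\max_\zeta H(\zeta,g)$. When the finite part of $g$ lies in $K_f$, this is the inverse square of the length of a shortest vector of the lattice $g_\infty^{-1}\bZ^2$, scaled to covolume one. So $\hgt$ is continuous, and it is proper by Mahler's criterion. By Lemma~\ref{l:height}(2), at most one cusp has $H(\zeta,g)>2$, and such a cusp attains the maximum.

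Put $K=\{\hgt\le4\}$. If $x\notin K$, then by Lemma~\ref{l:height}(1) one of the points $xd_\infty(2^{\pm1})$ has height $\hgt(x)/2$. Therefore
\begin{equation}\label{e:cover}
\{\hgt\le2^k\}\subset\bigcup_{|i|\le k}Kd_\infty(2^i)\qquad(k\in\bN).
\end{equation}

\section{Divergent orbits and the main theorem}\label{s:main}

\begin{definition}
Let $N<G$ be the group of elements whose endpoints at every place are $0$ and $\infty$, in some order. The \emph{divergent locus} is $\cD=\Ga\backslash\Ga N$.
\end{definition}

Let $\sigma=\smat{0&1\\1&0}$ and $W=\prod_v\{e,\sigma\}$. Then $N=TW$, and $N$ normalizes $T$. For $\omega\in W$ we have $\hgt(\Ga d(r)\omega)\ge\max(|r|,|r|^{-1})$, where $|r|$ is the idele norm. So the natural map $(\bQ^\times\backslash\bA^\times)\times W\to\XA$ is proper. It follows that $\cD$ is closed and consists of closed $T$-orbits of infinite volume. They are parametrized by the compact group $W/\langle\sigma\rangle$.

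\begin{theorem}\label{t:main}
Let $x\in\XA$.
\begin{enumerate}
\item If $x\notin\cD$, then $xT$ is dense in $\XA$. In particular, every $T$-orbit is closed or dense.
\item If at least one real endpoint of $x$ is irrational, then already $xT^+$ is dense in $\XA$.
\end{enumerate}
\end{theorem}

By a Radon measure we mean a Borel measure which is finite on compact sets.

\begin{theorem}\label{t:radon}
Every $T$-invariant Radon measure on $\XA$ is the sum of a multiple of $m$ and a measure supported on $\cD$. In particular, an ergodic one is a multiple of $m$ or of the invariant measure on a closed orbit.
\end{theorem}

\begin{theorem}\label{t:equi}
For every $A$-invariant probability measure $\mu$ on $\XA$ there are positive integers $n_j$ such that $\pi_*(\mu\, d_f(n_j))\to m_X$.
\end{theorem}

\begin{remark}
The measures $\pi_*(\mu\,d_f(n))$ are the Hecke neighbours of $\pi_*\mu$ along a branch, in the language of \cite[\S4]{AS}. The degenerate branches found there show that in Theorems~\ref{t:main}(2) and~\ref{t:equi} one cannot restrict $n$ to the powers of a given prime. Moreover, the Hecke neighbours of a closed geodesic can lose all their mass \cite[\S1.3]{AG}, so the uniform tightness proved in \cite{AG} is not available in our generality.
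\end{remark}

\section{Relations to other arguments}\label{s:relations}

The argument of \cite{AS} lifts a closed geodesic to an $S$-arithmetic extension, where its Hecke neighbours become translates of a single orbit. The unit which closes up the geodesic generates a dense subgroup of an open subgroup of a $p$-adic torus. Along a non-degenerate branch this piece of torus is transversal to the directions which are not expanded. It can then be thickened to a tube to which mixing applies, a device which goes back to Margulis's thesis.

We run this argument with a different stabilizer. A general geodesic has none, but we show that an orbit closure which is not everything meets $\cD$, and the points of $\cD$ are stabilized by copies of $\bQ^\times$. A rational prime then plays the part of the unit.

The adelic lift of the multiples of a number already appears in \cite{EFS}. Using a stabilizer to enlarge a small displacement is the method of the isolation theorems of Cassels and Swinnerton-Dyer \cite{CS} and of Furstenberg \cite{Fu}. Tomanov \cite{To} used units in a related way for locally divergent orbits.

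What is new is the control of the cusp in \S\ref{s:pradon} and \S\ref{s:pequi}. It rests on Lemma~\ref{l:sieve}, a second moment estimate in the manner of Gallagher's larger sieve \cite{Ga}. That many primes together can prevent escape of mass was shown by Soundararajan \cite{So} for Hecke--Maass forms. His proof uses their Fourier coefficients, which have no counterpart here.

\section{Proof of Theorem~\ref{t:main}}\label{s:pmain}

\subsection{Strategy of the proof}
A closed invariant set need not carry an invariant probability measure, but it always carries an invariant Radon measure. By Theorem~\ref{t:radon}, a proper one must then meet $\cD$. On the other hand, an orbit which approaches $\cD$ with a nonzero displacement in an expanding direction acquires in its closure a transversal piece of torus, and by mixing it is dense. We begin with the second point.

\subsection{Tubes and mixing}
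\begin{lemma}\label{l:tube}
Let $v$ be a place and $\Theta<\bA^\times$ a subgroup whose projection to $\bQ_v^\times$ is an open map. Let $Y\subset\XA$ be a closed $T_0$-invariant set containing $\Ga d(\Theta)g$ for some $g\in G$. Assume one of the following.
\begin{enumerate}
\item $g_v\infty\notin\{0,\infty\}$, and $Yd_v(r)\subset Y$ whenever $|r|\le1$.
\item $g_v0\notin\{0,\infty\}$, and $Yd_v(r)\subset Y$ whenever $|r|\ge1$.
\end{enumerate}
Then $Y=\XA$.
\end{lemma}
\begin{proof}
Right translation by $\sigma\in G_v$ exchanges the two cases, so assume (1). Suppose $Y\ne\XA$. Choose a nonempty open set $O$ and a neighbourhood $U$ of $e$ in $G$ with $O\cap YU=\varnothing$. As $T_0$ is compact, we may assume that it normalizes $U$.

Write $G=G_v\times G'$, and denote by a prime the component in $G'$. Let $P<G_v$ be the upper triangular group. Conjugation $h\mapsto d_v(r)^{-1}hd_v(r)$ multiplies the upper right entry by $r$. So there are identity neighbourhoods $V\subset P$ and $V'\subset G'$ with
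\begin{equation}\label{e:contract}
d_v(r)^{-1}VV'd_v(r)\subset U\qquad\text{whenever }|r|\le1.
\end{equation}

We claim that $d(\Theta)gVV'$ is a neighbourhood of $g$. Take an identity neighbourhood $V''\subset G'$ with $V''^{-1}V''\subset V'$, and let $\Theta_0$ be the set of $\theta\in\Theta$ with $(g^{-1}d(\theta)g)'\in V''$. By assumption its projection $\Theta_1$ to $\bQ_v^\times$ is a neighbourhood of $1$. We have
\[
d(\Theta_0)gVV'\supset \big(d_v(\Theta_1)g_vV\big)\times g'V''.
\]
Now $G_v/P=\bP^1(\bQ_v)$ via $h\mapsto h\infty$, and $\theta\mapsto d_v(\theta)g_v\infty=\theta^{-1}\cdot g_v\infty$ is a homeomorphism of $\bQ_v^\times$ onto an open subset of $\bP^1(\bQ_v)$. Hence $(\theta,h)\mapsto d_v(\theta)g_vh$ is an open map from $\bQ_v^\times\times P$ to $G_v$, and the claim follows.

So the interior $\cT$ of the tube $\Ga d(\Theta)gVV'T_0$ is nonempty and $T_0$-invariant. By \eqref{e:contract}, $\cT d_v(r)\subset YU$ for $|r|\le1$. By Lemma~\ref{l:mixing}, $\cT d_v(r)$ meets $O$ when $|r|$ is small. This is a contradiction.
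\end{proof}

\subsection{Isolation of the divergent locus}
\begin{lemma}\label{l:isolation}
Let $Y\ne\XA$ be closed with $YT^+\subset Y$. Let $p\ne q$ be primes, and let $\omega\in N$ be diagonal at $p$ and at $q$. Suppose that
\[
h_j=\smat{*&b_j\\c_j&*}\to1\text{ in }\GL_2(\bA),\qquad \Ga h_j\omega\in Y.
\]
Then $b_{j,\infty}=0$, $c_{j,p}=0$ and $c_{j,q}=0$ for all large $j$.
\end{lemma}
\begin{proof}
Let $\Sigma=\{p^kq^l:k,l\ge0\}$. For $n\in\Sigma$ we have $\omega^{-1}d(n)\omega\in T^+$. Writing $h^{(n)}=d(n)^{-1}hd(n)$, we obtain
\begin{equation}\label{e:conj}
\Ga h\omega\in Y\ \Longrightarrow\ \Ga h^{(n)}\omega\in Y\qquad(n\in\Sigma).
\end{equation}
The off-diagonal entries of $h_j^{(n)}$ are $nb_j$ and $c_j/n$, and its diagonal and determinant are those of $h_j$. So for any sequence $n_j\in\Sigma$, the only coordinates which can prevent $h_j^{(n_j)}$ from tending to $1$ are
\[
n_jb_{j,\infty},\qquad c_{j,p}/n_j,\qquad c_{j,q}/n_j.
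\]
Put $B_j=|b_{j,\infty}|$ and $C_j=\max(|c_{j,p}|,|c_{j,q}|)$. If the lemma fails, then along a subsequence one of the following cases holds.

\smallskip\noindent\textbf{Case 1:} $C_j>0$ and $B_j/C_j\to0$. We may assume that $C_j=|c_{j,p}|=p^{-k_j}$. Take $n_j=p^{k_j}$. The first and third coordinates tend to $0$, and along a subsequence the second tends to some $c\in\bZ_p^\times$. Hence $\Ga h\omega\in Y$, where $h=\smat{1&0\\c&1}\in G_p$.

The closure $\Theta$ of $\{q^l:l\ge0\}$ in $\bZ_p^\times$ is an infinite closed subgroup, and so it is open. Applying \eqref{e:conj} to $h$ with $n=q^l$ and using $YT_0=Y$, we get $\Ga d_p(\Theta)h\omega\subset Y$. As $h\omega_p\infty=1/c$, Lemma~\ref{l:tube} gives $Y=\XA$, a contradiction.

\smallskip\noindent\textbf{Case 2:} $B_j>0$ and $C_j/B_j$ is bounded. We may assume that all $b_{j,\infty}$ have the same sign $\varepsilon$. Fix $\beta>0$. Since $\log p/\log q$ is irrational, the ratio of consecutive elements of $\Sigma$ tends to $1$. As $B_j\to0$, we can therefore choose $n_j=p^{k_j}q^{l_j}$ with $k_j,l_j\to\infty$ and $n_jB_j\to\beta$. Then
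\[
|c_{j,p}/n_j|_p\le C_jp^{k_j}\ll n_jB_j\,q^{-l_j}\to0,
\]
and likewise at $q$. Thus $\Ga u_\infty(\varepsilon\beta)\omega\in Y$ for every $\beta>0$. Since $Y$ is $T_\infty$-invariant, it contains $\Ga A\,u_\infty(\varepsilon)\omega$. One of the real endpoints of $u_\infty(\varepsilon)\omega$ is $\varepsilon$, so Lemma~\ref{l:tube} with $v=\infty$ again gives $Y=\XA$.
\end{proof}

\subsection{Reaching the divergent locus}
\begin{lemma}\label{l:meets}
If $Y\neq\XA$ is nonempty and closed, and $YT^+\subset Y$, then $Y$ meets $\cD$.
\end{lemma}
\begin{proof}
The closed sets $Yd_f(n)$ decrease with respect to divisibility. Each is $A$-invariant, so it meets the compact set $K$ by \eqref{e:cover}. Their intersection is therefore nonempty, and it is $T$-invariant. So we may assume that $Y$ is $T$-invariant.

Fix $y\in Y$. For an idele $r$ put $\ell(r)=\sum_v\big|\log|r_v|_v\big|$. Let $J_k$ be the group of ideles which are units at all primes larger than $k$. Let $\mu_k$ be the image under $r\mapsto yd(r)$ of the finite measure $e^{-\ell(r)/k}\,dr$ on $J_k$, where $dr$ is a Haar measure. Since $\ell$ is subadditive and symmetric,
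\begin{equation}\label{e:harnack}
e^{-\ell(r)/k}\mu_k\le\mu_k\,d(r)\le e^{\ell(r)/k}\mu_k\qquad(r\in J_k).
\end{equation}
By \eqref{e:cover} and \eqref{e:harnack}, $\mu_k(K)>0$, and the measures $\mu_k/\mu_k(K)$ are uniformly bounded on each compact set. Let $\mu$ be a vague limit point of them. It is a Radon measure supported on $Y$ with $\mu(K)\ge1$, and it is $T$-invariant by \eqref{e:harnack}. Since $Y\ne\XA$, Theorem~\ref{t:radon} shows that $\mu$ is supported on $\cD$.
\end{proof}

\subsection{Concluding the proof}
\begin{proof}[Proof of Theorem~\ref{t:main}(1)]
Suppose that $xT$ is not dense. By Lemma~\ref{l:meets} it contains points $\Ga h_j\omega$ with $\omega\in N$ and $h_j\to1$. The set $Y=\overline{xT}\omega^{-1}$ is closed, proper and $T$-invariant, and it contains $\Ga h_j$. The set $Y\sigma$, with $\sigma\in\Ga$, has the same properties and contains $\Ga\sigma h_j\sigma$. Apply Lemma~\ref{l:isolation} to both, with the primes $2,3$. It follows that some $h=h_j$ is diagonal at $\infty$ and at $2$.

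Let $\theta$ be the idele equal to $1$ at $\infty$ and at $2$, and equal to $2$ at the odd primes. For $k\in\bZ$,
\[
\Ga d(\theta^k)h=\Ga h\,d_\infty(2^{-k})d_2(2^{-k})\in Y.
\]
So $\Ga d(\Theta)h\subset Y$, where $\Theta$ is the compact group $\overline{\theta^{\bZ}}$. For each odd $p$ this group projects onto an open subgroup of $\bZ_p^\times$, so the projection is an open map. By Lemma~\ref{l:tube}, the endpoints of $h$ at $p$ must be $0$ and $\infty$. Hence $h\in N$ and $x\in\cD$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}(2)]
Let $Y\ne\XA$ be closed with $YT^+\subset Y$, and let $x\in Y$. We must show that both real endpoints of $x$ are rational. By Lemma~\ref{l:meets}, applied to $\overline{xT^+}$, the orbit $xT^+$ contains points $\Ga h_j\omega$ with $\omega\in N$ and $h_j\to1$. After replacing $(h_j,\omega)$ by $(\sigma h_j\sigma,\sigma\omega)$ if necessary, $\omega$ is diagonal at two of the primes $2,3,5$, say $p$ and $q$. By Lemma~\ref{l:isolation}, some $g=h_j\omega$ is upper triangular at $p$ and $q$ and has $0$ as a real endpoint. We have shown so far:
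\begin{equation}\label{e:one}
\text{every point of $Y$ has at least one rational real endpoint.}
\end{equation}

Suppose that the other real endpoint $\beta$ of $g$ is irrational. By Furstenberg's theorem \cite{Fu}, the numbers $p^kq^l\beta$ with $k,l\ge0$ are dense modulo $1$. Choose $n_i\to\infty$ of the form $p^kq^l$, and integers $s_i$, with $n_i\beta-s_i\to\sqrt2$. The elements
\[
g_i=u(-s_i)\,d(n_i)^{-1}g\,d(n_i)
\]
represent points of $Y$. Their finite parts stay in a compact set, because $g_p$ and $g_q$ are upper triangular. Their real endpoints $-s_i$ and $n_i\beta-s_i$ tend to $\infty$ and $\sqrt2$. After translating by elements of $T_\infty$ and passing to a subsequence, the $g_i$ converge to some $g_*$ with real endpoints $\infty$ and $\sqrt2$, and $\Ga g_*\in Y$.

Since $\Ga\sqrt2$ consists of quadratic irrationals, one half of the orbit $\Ga g_*A$ is bounded. A limit point of that half lies in $Y$ and has a bounded $A$-orbit. By Lemma~\ref{l:height}(1) it has no rational real endpoint, which contradicts \eqref{e:one}.
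\end{proof}

\section{Proof of Theorem~\ref{t:radon}}\label{s:pradon}

Let $\mu$ be a $T$-invariant Radon measure. In this section implicit constants may depend on $\mu$. By Theorem~\ref{t:lind} it is enough to show that $\mu(\XA\smallsetminus\cD)<\infty$.

\subsection{The lifted measure}
Let $\widetilde X=\Ga\backslash(\bP^1(\bQ)\times G)$, the space of points of $\XA$ with a marked cusp. The functions $H$ and $z_v$ are defined on it. The formula
\[
\tmu(E)=\int\#\{\zeta:(\zeta,g)\in E\}\,d\mu(\Ga g)
\]
defines a $T$-invariant measure on $\widetilde X$, whose null sets project to $\mu$-null sets. The projection to $\XA$ is injective on $\{H>2\}$, so
\begin{equation}\label{e:finite}
\tmu(2<H\le R)=\mu(2<\hgt\le R)<\infty\qquad\text{for every }R.
\end{equation}

Put $\varpi_\infty=1/2$ and $\varpi_p=p$. Define $\tau_v:\widetilde X\to\widetilde X$ to be translation by $d_v(\varpi_v)$ on $\{|z_v|\le1\}$, and by its inverse on $\{|z_v|>1\}$. This map is injective and satisfies $\tmu(\tau_vE)=\tmu(E)$. By Lemma~\ref{l:height}(1) it multiplies $H$ by $|\varpi_v|_v$, and its image lies in $\{|z_v|\ne1\}$. Using $\tau_\infty$ we see that $\tmu(2^k<H\le2^{k+1})$ is non-increasing in $k$. With \eqref{e:finite} this gives
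\begin{equation}\label{e:linear}
\mu(\hgt\le2^L)\ll L\qquad(L\ge1).
\end{equation}

\subsection{Degenerate cusps}
We call a point of $\widetilde X$ \emph{degenerate at $v$} if $z_v\in\{0,\infty\}$, that is, if the marked cusp is an endpoint at $v$.

\begin{lemma}\label{l:allplaces}
Almost every point of $\widetilde X$ which is degenerate at one place is degenerate at every place.
\end{lemma}
\begin{proof}
Fix $v\ne v'$, $z\in\{0,\infty\}$ and $C>1$. It suffices to show that the set
\[
E=\{z_v=z,\ \ C^{-1}\le|z_{v'}|\le C,\ \ C^{-1}\le H\le C\}
\]
is null. Put $\lambda=|\varpi_{v'}|_{v'}<1$. For large $i$, on the translate $Ed_{v'}(\varpi_{v'}^i)$ we have
\[
|z_{v'}|\in\lambda^i[C^{-1},C],\qquad H\in\lambda^i[C^{-2},C^3].
\]
Translation by $d_v(\varpi_v)$ multiplies $H$ on $\{z_v=z\}$ by a constant different from $1$. So a further translation at $v$ gives a set $E_i\subset\{2<H\le R\}$, with $R$ independent of $i$. Along a sparse sequence of $i$ the sets $E_i$ are disjoint, as the values of $|z_{v'}|$ show. All of them have measure $\tmu(E)$, which must vanish by \eqref{e:finite}.
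\end{proof}

\begin{lemma}\label{l:degenerate}
For $\mu$-almost every $\Ga g\notin\cD$, no pair $(\zeta,g)$ is degenerate at any place.
\end{lemma}
\begin{proof}
By Lemma~\ref{l:allplaces} it suffices to show that almost every point which is degenerate at the real place lies over $\cD$. We treat $Z=\{z_\infty=0\}$; the case $z_\infty=\infty$ is symmetric. The projection to $\XA$ is injective on $Z$. Moreover, $Z$ is the disjoint union of the translates $Z_0d_\infty(2^k)$, $k\in\bZ$, of $Z_0=Z\cap\{1<H\le2\}$. Hence
\[
\int_{Z_0}\#\{k\in\bZ:\Ga gd_\infty(2^k)\in K\}\,d\tmu(\zeta,g)\le\mu(K)<\infty.
\]
So for almost every $(\zeta,g)\in Z$ we have $\hgt(\Ga gd_\infty(2^{-k}))>4$ for all large $k$. One step changes $H$ by a factor of at most $2$, so from some point on the height is attained by a single cusp $\zeta'$. By Lemma~\ref{l:height}(1) this forces $z_\infty(\zeta',g)=\infty$, and in particular $\zeta'\ne\zeta$.

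By Lemma~\ref{l:allplaces}, outside a null set both $\zeta$ and $\zeta'$ are endpoints of $g$ at every place. If $\gamma\in\Ga$ moves them to $0$ and $\infty$, then $\gamma g\in N$.
\end{proof}

\subsection{A sieve estimate}
For $Q\ge2$ let $\cP_Q$ be the set of primes in $(Q,2Q]$. Let $\delta_Q(\zeta,g)$ be the proportion of $p\in\cP_Q$ for which $|z_p(\zeta,g)|\ne1$. These are the primes at which a translation can increase $H(\zeta,g)$. The next lemma does not involve $\mu$, and will be used again in \S\ref{s:pequi}.

\begin{lemma}\label{l:sieve}
There is an absolute constant $c_0>0$ with the following property. If $0<\eta\le1$ and $1\le L\le c_0\eta^2Q$, then for every $g\in G$
\[
\sum_\zeta\delta_Q(\zeta,g)\le4,
\]
the sum being over the cusps with $H(\zeta,g)\ge2^{-L}$ and $\delta_Q(\zeta,g)\ge\eta$.
\end{lemma}
\begin{proof}
Take $k\ge1$ such cusps and let $s\ge k\eta$ be the sum of their $\delta_Q$. Put $P=|\cP_Q|$ and
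\[
E_\zeta=\{(p,\varepsilon)\in\cP_Q\times\{\pm1\}:|z_p(\zeta,g)|^{\varepsilon}<1\},
\]
so that $|E_\zeta|=\delta_Q(\zeta,g)P$. For $\zeta\ne\zeta'$, Lemma~\ref{l:height}(2) gives $2^{-2L}\le4Q^{-2|E_\zeta\cap E_{\zeta'}|}$, whence $|E_\zeta\cap E_{\zeta'}|\le2L/\log_2Q$. By Chebyshev's bound $P\log_2Q\gg Q$, this is at most $\eta^2P/4$ if $c_0$ is small enough. By Cauchy--Schwarz,
\[
(sP)^2\le2P\sum_{\zeta,\zeta'}|E_\zeta\cap E_{\zeta'}|\le2P\Big(sP+\frac{k^2\eta^2P}{4}\Big)\le2sP^2+\frac{(sP)^2}{2}.
\]
Thus $s\le4$.
\end{proof}

\subsection{Concluding the proof}
Restricting $\mu$ to the complement of $\cD$, we assume that $\mu(\cD)=0$ and prove that $\mu$ is finite. Put
\[
F=\{\tfrac12<|z_\infty|\le1,\ |z_2|=1\},\qquad t_{ij}=d_\infty(2^{-i})d_2(2^j)\quad(i,j\in\bZ).
\]
The sets $Ft_{ij}$ are disjoint, and by Lemma~\ref{l:degenerate} they cover almost all of $\widetilde X$. By Lemma~\ref{l:height}(1), translation by $t_{ij}$ multiplies $H$ on $F$ by at most $4\cdot2^{-|i|-|j|}$, and by exactly $2^{-i-j}$ when $i,j\ge0$. Let $F_k=F\cap\{2^k<H\le2^{k+1}\}$. If $F_kt_{ij}$ meets $\{H>8\}$, then $|i|+|j|<k$. Therefore
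\begin{equation}\label{e:sum}
\mu(\hgt>8)\ll\sum_{k\ge1}k^2\,\tmu(F_k).
\end{equation}
Every term is finite by \eqref{e:finite}. We show that $\tmu(F_k)\ll2^{-k/3}$ for large $k$.

Let $Q=2^{k-2}$ and $F'=F\cap\{2<H\le8\}$. For each $p\in\cP_Q$ the map $\tau_p$ sends $F_k$ into $F'\cap\{|z_p|\ne1\}$. Averaging over $p$ gives
\begin{equation}\label{e:average}
\tmu(F_k)\le\int_{F'}\delta_Q\,d\tmu\le\eta\,\tmu(F')+\int_{F''}\delta_Q\,d\tmu,
\end{equation}
where $\eta=Q^{-1/3}$ and $F''=F'\cap\{\delta_Q\ge\eta\}$.

Let $L=c_0Q^{1/3}$, and let $E$ be the union of the sets $F''t_{ij}$ with $0\le i,j\le L/2$. There are at least $L^2/4$ of them, they are disjoint, and translation by $t_{ij}$ preserves $\delta_Q$. On $E$ we have $\delta_Q\ge\eta$ and $2^{-L}\le H\le8$. By Lemma~\ref{l:height}(2), $E$ lies over $\{\hgt\le2^{L+3}\}$. By Lemma~\ref{l:sieve}, the sum of $\delta_Q$ over the points of $E$ in any one fibre is at most $4$. Using \eqref{e:linear} we obtain
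\[
\frac{L^2}{4}\int_{F''}\delta_Q\,d\tmu\le\int_E\delta_Q\,d\tmu\le4\mu(\hgt\le2^{L+3})\ll L.
\]
Since $\tmu(F')<\infty$, \eqref{e:average} now gives $\tmu(F_k)\ll Q^{-1/3}$. So the series \eqref{e:sum} converges and $\mu$ is finite. By Theorem~\ref{t:lind} it is a multiple of $m$.

Finally, the orbits in $\cD$ are the fibres of a continuous map to $W/\langle\sigma\rangle$, so an ergodic measure on $\cD$ lives on one of them. \qed

\section{Proof of Theorem~\ref{t:equi}}\label{s:pequi}

In this section all implicit constants are absolute. We show that however high in the cusp an $A$-invariant measure lies, a suitable $d_f(n)$ brings most of it back to a fixed compact set. This is done in stages.

\subsection{Lowering the height}
We use McDiarmid's inequality \cite{McD}: if a function $f$ of $k$ independent random variables changes by at most $\kappa$ when one variable is changed, then for $s>0$ each of the events $f\ge\mathbb Ef+s$ and $f\le\mathbb Ef-s$ has probability at most $\exp(-2s^2/(k\kappa^2))$.

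\begin{lemma}\label{l:step}
For every $A$-invariant probability measure $\mu$ on $\XA$ and every $k\in\bN$ there is $n\in\bN$ such that
\[
\big(\mu\,d_f(n)\big)\big(\hgt>2^{k^{3/4}}\big)\le\mu(\hgt>2^k)+O(k^{-1/2}).
\]
\end{lemma}
\begin{proof}
We may assume that $k$ is large. Put $Q=k^2$ and $L_0=k\log_2(2Q)$. Call $\Ga g$ \emph{exceptional} if some cusp satisfies
\begin{equation}\label{e:exc}
2^{-L_0}\le H(\zeta,g)\le2^k,\qquad\delta_Q(\zeta,g)\ge\tfrac14.
\end{equation}

\smallskip\noindent\textbf{Step 1: exceptional points are rare.} Let $L=c_0Q/16$, and follow $gd_\infty(2^t)$ for $0\le t\le L-L_0$. A cusp which satisfies \eqref{e:exc} at some such time has $H(\zeta,g)\ge2^{-L}$. By Lemma~\ref{l:sieve} there are at most $16$ of these cusps. For each of them $\log_2H$ is a piecewise linear function of $t$, with slopes $\pm1$ and at most one corner. So it satisfies \eqref{e:exc} for a total time of at most $2(L_0+k)$. By $A$-invariance, the exceptional set has $\mu$-measure at most $32(L_0+k)/(L-L_0)\ll k^{-1/2}$.

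\smallskip\noindent\textbf{Step 2: a single cusp.} Fix $x=\Ga g$ which is not exceptional and has $\hgt(x)\le2^k$. Let $p_1,\dots,p_k$ be independent and uniform in $\cP_Q$, let $n=p_1\cdots p_k$, and put
\[
f_\zeta=\log_2H(\zeta,gd_f(n)).
\]
Changing one $p_i$ changes $f_\zeta$ by at most $\kappa=2\log_2(2Q)$. We claim that $\mathbb Ef_\zeta\le0$ for every cusp. If $H(\zeta,g)<2^{-L_0}$, then $f_\zeta<0$ always. Otherwise $\delta_Q(\zeta,g)<\frac14$. By Lemma~\ref{l:height}(1), each factor $p_i$ with $|z_{p_i}(\zeta,g)|=1$ divides $H$ by $p_i$, and each other factor multiplies it by at most $p_i$. Hence
\[
\mathbb Ef_\zeta\le k+k\big(\tfrac14\log_2(2Q)-\tfrac34\log_2Q\big)\le0.
\]
Put $s=k^{3/4}-1$ and $\eta=\exp(-2s^2/(k\kappa^2))\ll k^{-1/2}$. By McDiarmid's inequality, each event $\Omega_\zeta=\{f_\zeta>k^{3/4}\}$ has probability at most $\eta$.

\smallskip\noindent\textbf{Step 3: all cusps together.} By Lemma~\ref{l:height}(2), $f_\zeta+f_{\zeta'}\le2$ for $\zeta\ne\zeta'$. In particular, the events $\Omega_\zeta$ are disjoint. Suppose that their union has probability larger than $3\eta$. Then there is a finite set $Z$ of cusps such that $\bigcup_{\zeta\in Z}\Omega_\zeta$ and $\bigcup_{\zeta\notin Z}\Omega_\zeta$ both have probability larger than $\eta$. The function $f=\max_{\zeta\in Z}f_\zeta$ exceeds $1+s$ on the first of these events and is below $1-s$ on the second. It too changes by at most $\kappa$ when one $p_i$ is changed. Whether $\mathbb Ef\le1$ or $\mathbb Ef>1$, this contradicts McDiarmid's inequality.

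So $\hgt(xd_f(n))>2^{k^{3/4}}$ with probability at most $3\eta$. Integrating over $x$ shows that the inequality of the lemma holds on average over $n$, and hence for some $n$.
\end{proof}

\begin{corollary}\label{c:return}
For every $A$-invariant probability measure $\mu$ on $\XA$ and every $k\in\bN$ there is $n\in\bN$ with $(\mu\,d_f(n))(\hgt>2^k)\ll k^{-1/2}$.
\end{corollary}
\begin{proof}
We may assume that $k$ is large. Put $k_0=k$ and $k_{i+1}=\lfloor k_i^{4/3}\rfloor\ge2k_i$. Choose $r$ with $\mu(\hgt>2^{k_r})\le k^{-1/2}$. Apply Lemma~\ref{l:step} successively with the parameters $k_r,k_{r-1},\dots,k_1$, each time to the translate just obtained. Since $k_{i+1}^{3/4}\le k_i$, the estimates can be chained, and the errors add up to $O(k^{-1/2})$.
\end{proof}

\subsection{Concluding the proof}
The $A$-invariant measures on $X$ of mass at most $1$ form a vaguely compact convex set, of which $m_X$ is an extreme point by ergodicity. Let $\cC$ be the closure in it of $\{\pi_*(\mu\,d_f(n)):n\in\bN\}$, and let $\cC'=\cC\cup\cC d_\infty(-1)$.

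Let $\mu_j$ be the average of the measures $\mu\,d_f(n)$ over the divisors $n$ of $(j!)^j$, averaged further over $T_0$ and $d_\infty(\pm1)$. For each prime $p$, the total variation of $\mu_jd_f(p)-\mu_j$ tends to $0$. Fix $k$, and let $n_j$ be given by Corollary~\ref{c:return} for $\mu_j$. A vague limit point of the measures $\mu_jd_f(n_j)$ is $T$-invariant and has mass $c=1-O(k^{-1/2})$. By Theorem~\ref{t:lind} it equals $cm$.

Thus $cm_X$ lies in the closed convex hull of $\cC'$. Letting $k\to\infty$, so does $m_X$. By Milman's converse to the Krein--Milman theorem, the extreme points of this hull belong to $\cC'$. So $m_X\in\cC'$, and since $m_X$ is invariant under $d_\infty(-1)$, we get $m_X\in\cC$. \qed

\section{Applications to continued fractions}\label{s:cf}

\subsection{The cross-section}
We use the classical coding of the geodesic flow, as presented in \cite[\S9.6]{EW} and \cite[\S9]{AS}. Take the part of the cross-section over the interior of $I_w$, and thicken it along the flow for a short time $\epsilon_0$. This gives open sets $B_w\subset B\subset X$, where $B$ comes from the whole cross-section, with the following properties.
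\begin{enumerate}
\item[(a)] $B$ and the $B_w$ are invariant under $d_\infty(-1)$, their boundaries are $m_X$-null, and $m_X(B_w)=\nug(I_w)\,m_X(B)>0$.
\item[(b)] Let $\beta$ be irrational. For large $t$, the point $\pi(x_\beta d_\infty(e^t))$ lies in $B$ exactly during a sequence of disjoint intervals $(t_i,t_i+\epsilon_0)$, indexed in increasing order by all large integers $i$. During the $i$'th interval it lies in $B_w$ if and only if $(a_{i+1}(\beta),\dots,a_{i+k}(\beta))=w$.
\end{enumerate}

\subsection{Proofs of the theorems on continued fractions}
\begin{proof}[Proof of Theorem~\ref{t:ray}]
By assumption there is a sequence of complete quotients of $\alpha$, with indices tending to infinity, which converges to the irrational number $\beta=[b_1;b_2,\dots]>1$. They have the form $\gamma_j\alpha$, where the $\gamma_j\in\PGL_2(\bZ)$ are distinct and $\gamma_j\infty\in[-1,0]$. So along a subsequence the endpoints of $\gamma_ju(\alpha)$ converge to two distinct points, one of which is $\beta$.

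We can then choose times $s_j$ so that $\gamma_ju(\alpha)d_\infty(e^{s_j})$ converges in $G_\infty$ along a subsequence. Since the $\gamma_j$ are distinct and the backward orbit of $x_\alpha$ diverges, $s_j\to+\infty$. As $\pi$ is proper, we may assume that $x_\alpha d_\infty(e^{s_j})$ converges to a point $x\in\XA$. This point has an irrational real endpoint.

By Theorem~\ref{t:main}(2) and (a), there are $n\in\bN$ and $t\in\bR$ with
\begin{equation}\label{e:hit}
\pi(x\,d_f(n)\,d_\infty(e^t))\in B_w.
\end{equation}
By \eqref{e:multiples}, $\pi(x_{n\alpha}d_\infty(e^{s_j+t}/n))\in B_w$ for all large $j$. By (b), the pattern $w$ occurs infinitely often in the c.f.e of $n\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:intro}]
The forward orbit of $x_\alpha$ stays in $\{\hgt\le R\}$, where $R$ depends only on $M$.

(1) The points whose entire $A$-orbit stays in $\{\hgt\le R\}$ form a compact set $Y_R$, and their real endpoints are irrational. By Theorem~\ref{t:main}(2), each $x\in Y_R$ satisfies \eqref{e:hit} for some $(n,t)$. This is an open condition on $x$, so finitely many pairs $(n,t)$ serve for all of $Y_R$. Any limit point of the forward orbit of $x_\alpha$ lies in $Y_R$, and we conclude as in the previous proof.

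(2) Choose $S_i\to\infty$ so that the uniform measures on the segments $\{x_\alpha d_\infty(e^t):0\le t\le S_i\}$ converge. The limit $\mu$ is an $A$-invariant probability measure. By (a), there is a weakly open set $\mathcal U\ni m_X$ of probability measures $\nu$ on $X$, all of which satisfy
\[
\Big|\frac{\nu(B_w)}{\nu(B)}-\nug(I_w)\Big|<\frac\epsilon2\qquad(w\in\mathcal W).
\]
By Theorem~\ref{t:equi} there is $n$ with $\pi_*(\mu\,d_f(n))\in\mathcal U$. By \eqref{e:multiples}, the uniform measures $\nu_i$ on the segments $\{\pi(x_{n\alpha}d_\infty(e^t)):0\le t\le S_i\}$ converge to this measure, so they eventually belong to $\mathcal U$. By (b),
\[
\frac{\nu_i(B_w)}{\nu_i(B)}=D_{N_i}(n\alpha,w)+o(1),
\]
where $N_i\to\infty$ is the number of passages through $B$ up to time $S_i$. This proves the theorem.
\end{proof}

\begin{thebibliography}{McD}

\bibitem[AG]{AG} M.~Aka and S.~Gonen Cohen, \emph{Equidistribution of Hecke neighbours and continued fraction patterns}, arXiv:2611.15558.

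\bibitem[AS]{AS} M.~Aka and U.~Shapira, \emph{On the evolution of continued fractions in a fixed quadratic field}, J. Anal. Math. \textbf{134} (2018), 335--397.

\bibitem[BL]{BL} J.~Bourgain and E.~Lindenstrauss, \emph{Entropy of quantum limits}, Comm. Math. Phys. \textbf{233} (2003), 153--171.

\bibitem[CS]{CS} J.~W.~S. Cassels and H.~P.~F. Swinnerton-Dyer, \emph{On the product of three homogeneous linear forms and indefinite ternary quadratic forms}, Philos. Trans. Roy. Soc. London Ser. A \textbf{248} (1955), 73--96.

\bibitem[EFS]{EFS} M.~Einsiedler, L.~Fishman and U.~Shapira, \emph{Diophantine approximations on fractals}, Geom. Funct. Anal. \textbf{21} (2011), 14--35.

\bibitem[EW]{EW} M.~Einsiedler and T.~Ward, \emph{Ergodic theory with a view towards number theory}, Grad. Texts in Math. 259, Springer, 2011.

\bibitem[Fu]{Fu} H.~Furstenberg, \emph{Disjointness in ergodic theory, minimal sets, and a problem in Diophantine approximation}, Math. Systems Theory \textbf{1} (1967), 1--49.

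\bibitem[Ga]{Ga} P.~X. Gallagher, \emph{A larger sieve}, Acta Arith. \textbf{18} (1971), 77--81.

\bibitem[HM]{HM} R.~Howe and C.~C. Moore, \emph{Asymptotic properties of unitary representations}, J. Funct. Anal. \textbf{32} (1979), 72--96.

\bibitem[Li1]{Li1} E.~Lindenstrauss, \emph{Adelic dynamics and arithmetic quantum unique ergodicity}, Current developments in mathematics 2004, Int. Press, 2006, 111--139.

\bibitem[Li2]{Li2} E.~Lindenstrauss, \emph{Invariant measures and arithmetic quantum unique ergodicity}, Ann. of Math. \textbf{163} (2006), 165--219.

\bibitem[Li3]{Li3} E.~Lindenstrauss, \emph{Recent progress on rigidity properties of higher rank diagonalizable actions and applications}, arXiv:2101.11114.

\bibitem[Mar]{Mar} G.~Margulis, \emph{Problems and conjectures in rigidity theory}, Mathematics: frontiers and perspectives, Amer. Math. Soc., 2000, 161--174.

\bibitem[Mau]{Mau} F.~Maucourant, \emph{A nonhomogeneous orbit closure of a diagonal subgroup}, Ann. of Math. \textbf{171} (2010), 557--570.

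\bibitem[McD]{McD} C.~McDiarmid, \emph{On the method of bounded differences}, Surveys in combinatorics 1989, Cambridge Univ. Press, 1989, 148--188.

\bibitem[So]{So} K.~Soundararajan, \emph{Quantum unique ergodicity for $\SL_2(\bZ)\backslash\mathbb H$}, Ann. of Math. \textbf{172} (2010), 1529--1538.

\bibitem[To]{To} G.~Tomanov, \emph{Locally divergent orbits on Hilbert modular spaces}, Int. Math. Res. Not. (2013), 1404--1433.

\end{thebibliography}

\end{document}
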